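# The dynamical Manin–Mumford and Bogomolov conjectures for regular polynomial endomorphisms of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a regular polynomial endomorphism of $\mathbb A^2$ in characteristic zero. We prove that every irreducible curve containing infinitely many preperiodic points of $f$ is preperiodic. Over $\overline{\mathbb Q}$ the same holds for curves containing distinct points of canonical height tending to zero. This removes the hypothesis on superattracting points at infinity from a theorem of Dujardin, Favre and Ruggiero.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic zero. A polynomial map $f$ of $\mathbb A^2_k$ of degree $d\ge2$ is *regular* if it extends to an endomorphism of $\mathbb P^2$. Up to conjugacy, these are the endomorphisms of $\mathbb P^2$ with a totally invariant line.

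**Theorem 1.** *Let $f$ be a regular polynomial endomorphism of $\mathbb A^2_k$, and let $C\subset\mathbb P^2$ be an irreducible curve.*

*(a) If $C$ contains infinitely many preperiodic points of $f$, then $C$ is preperiodic.*

*(b) If $k=\overline{\mathbb Q}$ and $C$ contains distinct points $\xi_n$ with canonical height $\hat h_f(\xi_n)\to0$, then $C$ is preperiodic.*

These are Zhang's dynamical Manin–Mumford and Bogomolov conjectures [Z1, Z3] for this class of maps, in their original form. For general polarized endomorphisms that form is false [GTZ].

### Previous results

- For power maps, (a) is due to Ihara, Serre and Tate [La], and (b) to Zhang [Z2].
- For split maps $(P(x),Q(y))$ the theorem is due to Ghioca, Nguyen and Ye [GNY].
- The best general result is that of Dujardin, Favre and Ruggiero [DFR1]. They prove Theorem 1 **provided that $C$ has a point at infinity which is not eventually superattracting**, and they predict that this hypothesis is unnecessary.
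- Gauthier and Taflin [GT] obtain uniform bounds for curves of bounded degree when $f$ is general. Gauthier and Y. Zhang [GaZ] prove the analogous conjecture for Hénon maps. Neither result covers the missing case.

What is new in Theorem 1 is that there is no hypothesis on $f$ or $C$. For example, every regular skew product $(P(x),Q(x,y))$ has a superattracting fixed point at infinity. For these maps [DFR1] does not apply to any graph $y=R(x)$ with $\deg R\ge2$. Our proof does not use the theorem of [DFR1].

### Method

In [DFR2], Dujardin, Favre and Ruggiero study superattracting germs $(z^d,w^c+\cdots)$ with $c<d$. They were motivated by the missing case, but do not treat it. Their idea is to view the action on branches of curves as a non-Archimedean dynamical system. Beyond an explicit escape radius this action is monomial, and the branches that never escape are tightly constrained because $c^n\ll d^n$.

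We use this idea twice. In the borderline case $c=d$, the escape radius selects a weighted compactification in which the curve avoids being confined to exceptional points (§3). For $c<d$, we show that the non-escaping branches in the orbit of an algebraic curve all lie on one curve of bounded degree (§6). This lets us pass from number fields to arbitrary fields (§7).

The other main ingredient is a Liouville theorem for functions that are harmonic along the Green current (§4). We apply it to the iterates of a non-preperiodic curve of height zero. It shows that the measure of maximal entropy at infinity is a harmonic measure, and a theorem of Lopes then gives a contradiction (§5).

## 2. Weighted compactifications

Let $a,b$ be coprime positive integers, and give $x,y$ the weights $a,b$. Write $R^+$ for the top weighted homogeneous part of a polynomial $R$. We call $f=(P,Q)$ *$(a,b)$-regular of degree $d\ge 2$* if $P,Q$ have weighted degrees $da,db$ and the only common zero of $P^+,Q^+$ is the origin. Then $f^n$ is $(a,b)$-regular of degree $d^n$. Regular means $(1,1)$-regular.

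Such an $f$ extends to an endomorphism of the weighted projective plane $X=\mathbb P(a,b,1)$, with coordinates $[x:y:z]$. The divisor $H=\operatorname{div}(z^{ab})$ is Cartier and ample, and $f^*H=dH$. Its support $E=X\setminus\mathbb A^2$ is a projective line with coordinate $t=y^a/x^b$. On $E$, the map $f$ induces the rational map
$$f_E=(Q^+)^a/(P^+)^b$$
of degree $d$. We write $\overline C$ for the closure in $X$ of an affine curve $C$.

A point of $E$ is *exceptional* if its backward orbit under $f_E$ is finite. There are at most two such points. They form a totally invariant set, which is the same for all iterates of $f_E$. A fixed point is exceptional if and only if its local degree is $d$.

If $k=\overline{\mathbb Q}$, let $\hat h$ be the canonical height of $(X,f,H)$. Call an irreducible curve *small* if it contains distinct points with $\hat h\to0$. The Weil height satisfies
$$h([x:y:1])\le h([x^b:y^a:1])\le\max(a,b)\,h([x:y:1]).$$
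So if $f$ is both regular and $(a,b)$-regular of degree $d$, the two notions of small affine curve agree.

**Theorem 2.** *Let $f$ be $(a,b)$-regular, and let $C\subset\mathbb A^2$ be an irreducible curve such that $\overline C\cap E$ contains a non-exceptional point. Suppose that $C$ contains infinitely many preperiodic points, or that $k=\overline{\mathbb Q}$ and $C$ is small. Then $C$ is preperiodic.*

In proving either theorem we may replace $f$ by an iterate and $C$ by a forward image.

## 3. Theorem 2 implies Theorem 1

**Lemma 3.1.** *Let $f=(P,Q)$ be regular of degree $d$, with $[1:0:0]\in\mathbb P^2$ totally invariant. Let $B$ be a branch at this point of an irreducible affine curve. Then one of the following holds.*

1. *$Q\in k[y]$, and $y$ has no pole on $B$.*
2. *For some weights $(a,b)$, the map $f$ is $(a,b)$-regular of degree $d$, and $B$ meets $E$ at a non-exceptional point.*

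*Proof.* By total invariance, the degree $d$ part of $Q$ is $\beta y^d$ with $\beta\neq0$. By regularity, $P$ contains a term $\alpha x^d$ with $\alpha\ne0$. Put
$$s=\frac{\operatorname{ord}_By}{\operatorname{ord}_Bx}\in[-\infty,1),\qquad s_0=\max\Big(\{0\}\cup\Big\{\frac{i}{d-j}: x^iy^j\text{ occurs in }Q,\ j<d\Big\}\Big).$$
Then $s_0<1$, and $s_0=0$ exactly when $Q\in k[y]$. (In the local coordinates $1/x,\,y/x$, the number $e^{s_0-1}$ is the analogue for $c=d$ of the escape radius $\rho_0$ of [DFR2, §3].)

If $\max(s,s_0)=0$, then (1) holds. Otherwise write $\max(s,s_0)=b/a$ in lowest terms, so that $a>b\ge1$. For these weights $P^+=\alpha x^d$. Since $b/a\ge s_0$, the polynomial $Q$ has weighted degree $bd$, and
$$Q^+=\beta y^e\prod_{i=1}^r(y^a-t_ix^b),\qquad e+ar=d,\quad t_i\ne0 .$$
Thus $f$ is $(a,b)$-regular, and
$$f_E(t)=\gamma\, t^e\prod_{i=1}^r(t-t_i)^a,\qquad\gamma\neq0.$$
The branch $B$ meets $E$ at the value $t(B)$ of $y^a/x^b$. This value is finite because $s\le b/a$.

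If $s>s_0$, then $r=0$ and $t(B)\ne0$. So $t(B)$ is not exceptional for $f_E=\gamma t^d$.

If $s\le s_0$, then $r\ge1$, so $f_E$ has a nonzero multiple root. A polynomial with a finite exceptional point $t_0$ has the form $\gamma(t-t_0)^d+t_0$, and such a polynomial has no nonzero multiple root. So again $t(B)$ is not exceptional. ∎

*Proof of Theorem 1, assuming Theorem 2.* The line at infinity is invariant, so we may take $C$ affine. By Theorem 2 with weights $(1,1)$, we may assume that all points of $C$ at infinity are exceptional. Replace $f$ by $f^2$ and change coordinates linearly. These points are then totally invariant and lie in $\{[1:0:0],[0:1:0]\}$.

By Theorem 2 again, we may assume that alternative (1) of Lemma 3.1 holds for every branch at $[1:0:0]$. Likewise we may assume that it holds, with $x$ and $y$ exchanged, for every branch at $[0:1:0]$.

Suppose that only one of the two points occurs, say $[1:0:0]$. Then $Q\in k[y]$ and $y$ has no pole on $C$, so $C=\{y=y_0\}$. The point $y_0$ is preperiodic for $Q$. In case (a) this is clear. In case (b) it follows from $\hat h_Q(y_0)\le\hat h_f(\xi_n)\to0$. Hence $C$ is preperiodic.

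Suppose that both points occur. Then $f=(P(x),Q(y))$, and $C$ dominates both coordinate axes. If $P$ or $Q$ is not conjugate to a power map or to $\pm$ a Chebyshev polynomial, then [GNY, Theorem 1.1] states that $C$ is preperiodic, in both cases (a) and (b).

Otherwise, after affine changes of $x$ and $y$, the map $(u,v)\mapsto(\pm u^d,\pm v^d)$ of $\mathbb G_m^2$ is semiconjugate to $f$. Each component of the semiconjugacy has the form $u$ or $u+u^{-1}$. Some component of the preimage of $C$ contains infinitely many torsion points, or distinct points of height tending to zero. By [La] and [Z2] it is a torsion coset. It is therefore preperiodic, and so is $C$. ∎

## 4. A Liouville theorem along the Green current

This section takes place on $\mathbb P^2(\mathbb C)$ and involves no dynamics. Let $L$ be the line at infinity and $\omega$ the Fubini–Study form of mass $1$. Normalize $dd^c$ so that $dd^c\log|R|$ is the current of integration on $\operatorname{div}R$.

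Let $G\ge0$ be a continuous plurisubharmonic (psh) function on $\mathbb C^2$ such that
$$g=G-\tfrac12\log(1+|x|^2+|y|^2)$$
extends continuously to $\mathbb P^2$. Then $T=\omega+dd^cg$ is a positive closed current with continuous potentials. Put
$$\mu=T\wedge T,\qquad \mu_L=[L]\wedge T .$$

Let $\mathcal P$ be the set of functions $\psi$ such that $\psi+g$ is $\omega$-psh and not identically $-\infty$. Give it the $L^1$ topology, and write $T_\psi=T+dd^c\psi$. We use the following standard facts ([BT], [De, Ch. III], [GuZ]).

- The set $\mathcal P$ contains the constants and is stable under maxima. Every positive closed $(1,1)$-current of mass $1$ is some $T_\psi$.
- A subset of $\mathcal P$ on which $\int\psi\,\omega^2$ is bounded is relatively compact in $\mathcal P$.
- Every $\omega$-psh function is a decreasing limit of smooth ones. Hence every element of $\mathcal P$ is a decreasing limit of continuous elements of $\mathcal P$.
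- For a positive closed $(1,1)$-current $S$, the measure $S\wedge T=S\wedge\omega+dd^c(gS)$ is positive, has the same mass as $S$, and is weakly continuous in $S$.
- One may integrate by parts with differences of continuous quasi-psh functions.

**Lemma 4.1.** *(i) The map $\psi\mapsto\int\psi\,d\mu$ is finite and continuous on $\mathcal P$, and its zero set is compact.*

*(ii) The following quantity is symmetric in $\psi,\chi\in\mathcal P$:*
$$I(\psi,\chi)=\int\psi\;T_\chi\wedge T-\int\psi\,d\mu\ \in[-\infty,\infty).$$

*Proof.* (i) We have $\mu-\omega^2=dd^cg\wedge(T+\omega)$. So for continuous $\psi$,
$$\int\psi\,d\mu=\int\psi\,\omega^2+\int g\,(T_\psi-T)\wedge(T+\omega).$$
Taking decreasing limits gives this for all $\psi\in\mathcal P$. The last integral is continuous in $\psi$ and bounded by $4\|g\|_\infty$. This proves (i).

(ii) If both functions are continuous, integrate by parts. If only $\chi$ is continuous, approximate $\psi$ from above, using monotone convergence for $I(\psi,\chi)$ and weak continuity for $I(\chi,\psi)$. In general, take continuous $\chi_j\downarrow\chi$. Since $\psi$ is upper semicontinuous,
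$$I(\chi,\psi)=\lim_j I(\chi_j,\psi)=\lim_j I(\psi,\chi_j)\le I(\psi,\chi).$$
Exchanging $\psi$ and $\chi$ gives equality. ∎

**Lemma 4.2.** *If $\varphi\in\mathcal P$ satisfies $T_\varphi\wedge T=\mu$ and $\int\varphi\,d\mu=0$, then $\varphi=0$ $\mu$-almost everywhere.*

*Proof.* The hypothesis gives $I(\chi,\varphi)=0$ for all $\chi\in\mathcal P$. By symmetry,
$$\int\varphi\;S\wedge T=0\quad\text{for every positive closed }(1,1)\text{-current }S.\tag{1}$$
We will show that we may take $S=e^\varphi T$.

Choose smooth $\omega$-psh functions $v_j\downarrow\varphi+g$ and $g_j\downarrow g$. By Dini's theorem, $\varepsilon_j=\|g_j-g\|_\infty\to0$. Put
$$\phi_j=v_j-g_j,\qquad \omega_j=\omega+dd^cv_j,\qquad T_j=\omega+dd^cg_j.$$
The functions $\phi_j$ are smooth, uniformly bounded above, and converge pointwise to $\varphi$. By Stokes' theorem,
$$\mathcal E_j:=\int d\phi_j\wedge d^c\phi_j\wedge T=\int\phi_j\,T_j\wedge T-\int\phi_j\,\omega_j\wedge T .$$
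Since $\phi_j\ge\varphi-\varepsilon_j$, equation (1) gives $\int\phi_j\,\omega_j\wedge T\ge-\varepsilon_j$. Since $0\le g_j-g\le\varepsilon_j$ and $dd^c\phi_j\le\omega_j$, we also have
$$\int\phi_j\,T_j\wedge T=\int\phi_j\,d\mu+\int(g_j-g)\,dd^c\phi_j\wedge T\le\int(v_j-g)\,d\mu+\varepsilon_j .$$
The right side tends to $\int\varphi\,d\mu=0$. As $\mathcal E_j\ge0$, we get $\mathcal E_j\to0$.

For a smooth $1$-form $\theta$, the Cauchy–Schwarz inequality gives
$$\Big|\int e^{\phi_j}\,d\theta\wedge T\Big|=\Big|\int e^{\phi_j}\,d\phi_j\wedge\theta\wedge T\Big|\le \mathrm{const}(\theta)\,\mathcal E_j^{1/2}\longrightarrow0 .$$
By dominated convergence, the positive current $S=e^\varphi T$ is closed.

Next,
$$S\wedge T=\lim_j S\wedge T_j=\lim_j e^\varphi\,T_j\wedge T=e^\varphi\mu .$$
The first equality holds because $g_j\to g$ uniformly. For the last, write locally $T_j=dd^cu_j$ and $T=dd^cu$, with $u_j\downarrow u$. Then $e^\varphi$ is the product of the continuous function $e^{-u}$ and the bounded psh function $e^{\varphi+u}$. So the Bedford–Taylor convergence theorem [De, Theorem III.3.7] applies.

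Now (1) gives $\int\varphi e^\varphi\,d\mu=0$, and hence $\int\varphi(e^\varphi-1)\,d\mu=0$. The integrand is positive wherever $\varphi\ne0$. ∎

**Proposition 4.3.** *Let $D_n$ be nonzero effective divisors on $\mathbb P^2$ not containing $L$, and put $S_n=[D_n]/\deg D_n$. Assume that:*

1. *each measure $S_n\wedge T$ is supported on the compact set $\{G=0\}$;*
2. *$S_n\wedge T\to\mu$;*
3. *the probability measure $\nu=(D_n\cdot L)/\deg D_n$ on $L$ does not depend on $n$.*

*Then there is a continuous function $\phi:L\to[-\infty,\infty)$ with $dd^c\phi=\nu-\mu_L$ that vanishes on the support of $\mu_L$.*

*Proof.* By the first two assumptions, $G=0$ on the support of $\mu$. The function $-G$ belongs to $\mathcal P$, and $T_{-G}=[L]$. So Lemma 4.1(ii) gives, for all $\psi\in\mathcal P$,
$$\int\psi\,d\mu-\int\psi\,d\mu_L=\int G\;T_\psi\wedge T\ \ge0.\tag{2}$$

Let $R_n$ be an affine equation of $D_n$, and put
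$$\varphi_n=\frac{\log|R_n|}{\deg D_n}-G.$$
This extends to a continuous map $\mathbb P^2\to[-\infty,\infty)$. It lies in $\mathcal P$, and $T_{\varphi_n}=S_n$. Scale $R_n$ so that $\int\varphi_n\,d\mu=0$.

By (2) and the first assumption, $\int\varphi_n\,d\mu_L=0$. Also $dd^c(\varphi_n|_L)=\nu-\mu_L$. These two conditions determine $\varphi_n|_L$, so $\phi=\varphi_n|_L$ does not depend on $n$.

By Lemma 4.1(i), after passing to a subsequence, $\varphi_n\to\varphi$ in $\mathcal P$ with $\int\varphi\,d\mu=0$. The second assumption gives $T_\varphi\wedge T=\mu$. By Lemma 4.2, $\varphi=0$ $\mu$-almost everywhere.

Apply (2) to $\max(\varphi_n,0)$, which converges in $\mathcal P$ to $\max(\varphi,0)$. We get
$$\int\max(\phi,0)\,d\mu_L\le\int\max(\varphi_n,0)\,d\mu\longrightarrow\int\max(\varphi,0)\,d\mu=0 .$$
So $\phi\le0$ $\mu_L$-almost everywhere. Since $\int\phi\,d\mu_L=0$, the function $\phi$ vanishes $\mu_L$-almost everywhere. By continuity it vanishes on the support of $\mu_L$. ∎

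## 5. Proof of Theorem 2 over $\overline{\mathbb Q}$

### 5.1. A one-variable lemma

Let $F$ be a complex rational map of degree at least $2$. Its measure of maximal entropy $\mu_F$ is invariant and ergodic, and its support is the Julia set $J$ [Ly]. We use the following theorem of Lopes [Lo]; see also [OS, Theorem 1].

> If $\infty$ is a fixed point in the Fatou set of $F$, and $\mu_F$ is the harmonic measure with pole $\infty$ of the Fatou component containing $\infty$, then $F$ is a polynomial.

**Lemma 5.1.** *Let $\nu=\sum\lambda_i\delta_{p_i}$, with all $\lambda_i>0$, be a probability measure on finitely many fixed points of $F$. Suppose that a continuous function $\phi:\mathbb P^1\to[-\infty,\infty)$ satisfies $dd^c\phi=\nu-\mu_F$ and vanishes on $J$. Then every $p_i$ is exceptional.*

*Proof.* Since $\phi(p_i)=-\infty$, the point $p_i$ lies in a Fatou component $\Omega_i$. Julia sets are uniformly perfect [MR], so $\Omega_i$ is regular for the Dirichlet problem. Let $\mathcal G_i$ be its Green function with pole $p_i$, extended by zero. Then $dd^c\mathcal G_i=\eta_i-\delta_{p_i}$, where $\eta_i$ is the harmonic measure of $\Omega_i$ with pole $p_i$.

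The function $\phi+\sum\lambda_i\mathcal G_i$ is continuous, vanishes on $J$, and is harmonic off $J$. So it is zero, and
$$\mu_F=\sum\lambda_i\eta_i.$$

Each $\eta_i$ is $F$-invariant. Indeed, $F$ maps $\Omega_i$ to itself and $\partial\Omega_i$ to itself. If $u$ is continuous on $\overline{\Omega_i}$ and harmonic in $\Omega_i$, then so is $u\circ F$, and the two functions agree at $p_i$.

An ergodic measure is extremal among invariant probability measures, so $\eta_i=\mu_F$ for each $i$. Move $p_i$ to $\infty$ and apply Lopes' theorem. ∎

### 5.2. Heights

Let $f$ and $C$ be as in Theorem 2, defined over a number field $K\subset\overline{\mathbb Q}\subset\mathbb C$. Preperiodic points have height zero, so in both cases $C$ is small. Write $f^n=(P_n,Q_n)$. For each place $v$ of $K$ put
$$G_v=\lim_{n\to\infty}d^{-n}\log\max\big(1,|P_n|_v^{1/a},|Q_n|_v^{1/b}\big)\ge0 .$$
We use three standard results.

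**(A) The canonical metric** [Z1, §2]. The bundle $\mathcal O(H)$ has a continuous semipositive adelic metric $\overline H$ with $\|z^{ab}\|_v=e^{-abG_v}$. The associated height is $\hat h$, and $\hat h(X)=0$.

For a geometrically irreducible subvariety $Y$ defined over $K$, let $\mu_{Y,v}$ be the probability measure proportional to $c_1(\overline H|_Y)_v^{\dim Y}$. At the place $v_0$ given by $K\subset\mathbb C$, write simply $\mu_Y$. In particular, $\mu_E$ is the measure of maximal entropy of $f_E$.

**(B) The height of a curve** ([CT]; [Z1, Theorem 1.10]). For a curve $Y\ne E$, let $\nu_Y$ be the zero-cycle $Y\cdot H$ divided by its degree. The normalized height of $Y$ satisfies
$$2\hat h(Y)=\int\hat h\,d\nu_Y+ab\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\int G_v\,d\mu_{Y,v},$$
and $\hat h(Y)$ is at most the essential minimum of $\hat h$ on $Y$.

**(C) Equidistribution** [Yu, Theorem 3.1]. Suppose $\hat h(Y)=0$. Let $\xi_n\in Y(\overline{\mathbb Q})$ satisfy $\hat h(\xi_n)\to0$, and suppose that no proper closed subset of $Y$ contains infinitely many terms. Then the uniform measures on the Galois orbits of the $\xi_n$ converge to $\mu_Y$.

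All terms on the right in (B) are nonnegative. So, as in [DFR1, §1], if $Y\neq E$ is a small curve then
$$\hat h(Y)=0,\qquad Y\cap E\text{ consists of preperiodic points},\qquad \operatorname{supp}\mu_Y\subset\{G_{v_0}=0\}.\tag{3}$$

### 5.3. The proof

Suppose that the curves $Y_n=f^n(\overline C)$ are pairwise distinct. They are all small and defined over $K$.

*The trace at infinity is constant.* By (3), after replacing $f$ by an iterate and $C$ by an image, all points of $Y_0\cap E$ are fixed. At least one of them is non-exceptional. The projection formula and $f^*H=dH$ give $\nu_{Y_{n+1}}=f_*\nu_{Y_n}$. Hence $\nu_{Y_n}=\nu_{Y_0}$ for all $n$.

*The measures $\mu_{Y_n}$ converge to $\mu_X$.* Enumerate the $K$-irreducible curves of $X$ as $Z_1,Z_2,\dots$, and fix a metric for the weak topology on probability measures on $X(\mathbb C)$. By (C) applied to $Y_n$, we can choose $\xi_n\in Y_n(\overline{\mathbb Q})$ such that:

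- $\hat h(\xi_n)<1/n$;
- $\xi_n$ lies on none of $Z_1,\dots,Z_n$ other than $Y_n$;
- the uniform measure on the Galois orbit of $\xi_n$ is within $1/n$ of $\mu_{Y_n}$.

Since the $Y_n$ are distinct, each $Z_i$ contains only finitely many terms of this sequence. So (C) applies on $X$, and $\mu_{Y_n}\to\mu_X$.

*Passing to $\mathbb P^2$.* The map
$$\pi:\mathbb P^2\to X,\qquad[x:y:z]\mapsto[x^a:y^b:z]$$
is the quotient by a finite group $\Gamma$, which multiplies $x$ and $y$ by $a$-th and $b$-th roots of unity. We have $\pi^*H=abL$. By (A), the function $G=G_{v_0}\circ\pi$ satisfies the assumptions of §4, and $abT=\pi^*c_1(\overline H)_{v_0}$.

Let $D_n=\pi^*Y_n$. In the notation of §4, the probability measures
$$S_n\wedge T,\qquad \mu,\qquad \frac{D_n\cdot L}{\deg D_n},\qquad\mu_L$$
are $\Gamma$-invariant. By the projection formula, their images under $\pi$ are
$$\mu_{Y_n},\qquad\mu_X,\qquad\nu_{Y_n},\qquad\mu_E.$$
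The map $\pi_*$ is a homeomorphism from the $\Gamma$-invariant probability measures on $\mathbb P^2$ onto the probability measures on $X(\mathbb C)$. So all three assumptions of Proposition 4.3 hold.

Let $\phi$ be the resulting function on $L$, and let $\phi_E$ be its sum over the fibres of $L\to E$, counted with multiplicity. Then
$$dd^c\phi_E=\nu_{Y_0}-\mu_E.$$
The support of $\mu_L$ is $\Gamma$-invariant, so $\phi_E$ vanishes on the support of $\mu_E$, which is the Julia set of $f_E$. By Lemma 5.1, every point of $Y_0\cap E$ is exceptional. This contradiction proves Theorem 2 over $\overline{\mathbb Q}$. ∎

## 6. Branches at a point of small relative degree

We return to an arbitrary field $k$. The next proposition is a global form of the dichotomy between escaping and non-escaping branches in [DFR2].

**Proposition 6.1.** *There is an integer $N=N(a,b,d,\delta)$ with the following property. Let $f$ be $(a,b)$-regular of degree $d$, and let $C\subset\mathbb A^2$ be a preperiodic irreducible curve of ordinary degree at most $\delta$. Suppose that $\overline C$ passes through a fixed point $p$ of $f_E$ of local degree $c<d$. Then the orbit of $C$ contains at most $N$ curves.*

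*Proof.* Exchanging $x$ and $y$ if necessary, write $p=[1:w_0:0]$. Put $\Lambda=y^a-w_0^ax^b$. Since $f_E^n$ has local degree $c^n$ at $p$,
$$\Lambda\circ f^n=\Lambda^{c^n}U_n+V_n .\tag{4}$$
Here $U_n$ is a form of degree $d^n-c^n$ in $x^b,y^a$ with $U_n(1,w_0)\ne0$, and $V_n$ has weighted degree less than $abd^n$.

Fix a branch $B$ of $\overline C$ at $p$. Extend the absolute value $e^{-\operatorname{ord}_B}$ of $k(C)$ to an algebraic closure. Let $\xi_0=(x,y)$ be the generic point of $C$, and put
$$\xi_j=(x_j,y_j)=f^j(\xi_0),\qquad r_j=\max\big(|x_j|^{1/a},|y_j|^{1/b}\big).$$
Regularity gives $r_j=r_0^{d^j}\ge e^{d^j/(ab)}$. Each $\xi_j$ reduces to $p$. Choosing a suitable $a$-th root of $x_j$, we can therefore write
$$\xi_j=\big(u_j^{-a},\,(w_0+w_j)u_j^{-b}\big),\qquad|u_j|=r_j^{-1},\quad|w_j|<1 .$$

*Step 1: the branch does not escape.* Define $\alpha_j\in(0,\infty]$ by $|\Lambda(\xi_j)|=r_j^{\,ab-\alpha_j}$. This number depends only on the branch $f^j(B)$ of $f^j(C)$. Since $C$ is preperiodic, the $\alpha_j$ take finitely many values.

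In (4) with $n=1$, the first term has absolute value $r_j^{\,abd-c\alpha_j}$ at $\xi_j$. The second has absolute value at most $r_j^{\,abd-1}$. So if $\alpha_j<1/c$, then $\alpha_{j+1}=(c/d)\alpha_j$, and the sequence decreases strictly from then on. This is impossible. Hence
$$\alpha_j\ge1/c\quad\text{for all }j.\tag{5}$$

*Step 2: an auxiliary polynomial.* Put $\kappa=ab\delta+2$, and let $n$ be the least integer with $\big(d/(d-1)\big)^n\ge2a^2b\kappa^2d$. Put
$$D=2a^2b\kappa c^n,\qquad M=\kappa D .$$
Since $c\le d-1$, the choice of $n$ gives $d^n/c\ge M$.

For a polynomial $R$ of weighted degree at most $m$, write
$$R^{[m]}(u,w)=u^mR\big(u^{-a},(w_0+w)u^{-b}\big)\in k[u,w].$$
Let $W=(\Lambda\circ f^n)^{[abd^n]}$. By (4), $W(0,w)$ vanishes at $w=0$ to order at most $ac^n$. So the ideal $\mathfrak a=(u^M,W)$ of the local ring $k[u,w]_{(u,w)}$ has colength at most
$$aMc^n=\frac{D^2}{2ab}.$$
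There are more than $D^2/(2ab)$ monomials of weighted degree at most $D$. Hence there is a nonzero polynomial $R$ of weighted degree at most $D$ with $R^{[D]}\in\mathfrak a$.

*Step 3: $R$ vanishes on the orbit of $C$.* By (5), for every $j$,
$$|W(u_j,w_j)|=r_j^{-d^n\alpha_{j+n}}\le r_j^{-M}.$$
Elements of the local ring have absolute value at most $1$ at $(u_j,w_j)$. Thus $|R^{[D]}(u_j,w_j)|\le r_j^{-M}$, and
$$|R(\xi_j)|\le r_j^{\,D-M}=r_j^{-(ab\delta+1)D}<e^{-\delta Dd^j}.$$
So $R\circ f^j$ vanishes on $B$ to order greater than $\delta Dd^j$. It has ordinary degree at most $Dd^j$, so it has at most $\delta Dd^j$ poles on the smooth projective model of $C$. It therefore vanishes identically on $C$.

Every $f^j(C)$ is thus a component of $\{R=0\}$. There are at most $D\le2a^2b\kappa d^n$ such components. ∎

## 7. Proof of Theorem 2 over any field

A *specialization* is a homomorphism $\sigma:\mathcal O\to\overline{\mathbb Q}$, where $\mathcal O$ is a valuation ring of $k$ with maximal ideal $\ker\sigma$. Every homomorphism from a subring of $k$ to $\overline{\mathbb Q}$ extends to a specialization.

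We say that a property holds for *general* $\sigma$ if it holds whenever $\mathcal O$ contains a certain finite subset of $k$. Such $\sigma$ exist by the Nullstellensatz.

Let $f,C$ be as in Theorem 2, with $C$ containing infinitely many preperiodic points. Let $p\in\overline C\cap E$ be non-exceptional. For general $\sigma$:

- The map $f$ is defined over $\mathcal O$, and the ideal $(P^+,Q^+)\subset\mathcal O[x,y]$ contains powers of $x$ and $y$. In particular $f^\sigma$ is $(a,b)$-regular of degree $d$.
- The curve $C^\sigma$ is irreducible of the same degree as $C$, by the Bertini–Noether theorem, and its closure contains $p^\sigma$.

The first lemma follows the strategy of the specialization argument in [DFR1].

**Lemma 7.1.** *Let $\mathcal S\subset\mathbb A^2(k)$ be an infinite set of preperiodic points. For general $\sigma$, we have $\mathcal S\subset\mathcal O^2$ and $\sigma(\mathcal S)$ is infinite.*

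*Proof.* By the condition on $(P^+,Q^+)$, the algebra $\mathcal O[x,y]/(f^n-f^m)$ is finite over $\mathcal O$ whenever $n>m$. So all preperiodic points lie in $\mathcal O^2$.

We claim that only finitely many periodic points specialize to a given point $q$. We may assume that $q$ is fixed by $(f^\sigma)^r$ for some $r\ge1$. Let $m_n$ be its multiplicity as a fixed point of $(f^\sigma)^{rn}$. This multiplicity is the fixed point index. By Shub and Sullivan [SS], the indices at a fixed point that is isolated for all iterates are bounded. So $(m_n)$ is bounded.

The ring $\mathcal O$ is henselian, since $k$ is algebraically closed. Hence $\mathcal O[x,y]/(f^{rn}-\mathrm{id})$ is a product of local rings. By Nakayama's lemma, the factor at $q$ is generated by $m_n$ elements as an $\mathcal O$-module. So at most $m_n$ fixed points of $f^{rn}$ specialize to $q$. This proves the claim.

If the orbits of the points of $\mathcal S$ end in infinitely many cycles, the lemma follows from the claim.

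Otherwise let $Z$ be the union of these finitely many cycles. For general $\sigma$, specialization is injective on the finite set $f^{-1}(Z)$, which contains $Z$. The first time at which $\xi\in\mathcal S$ enters $Z$ then equals the first time at which $\sigma(\xi)$ enters $\sigma(Z)$. These times are unbounded, because $f$ is finite and $\mathcal S$ is infinite. So $\sigma(\mathcal S)$ is infinite. ∎

**Lemma 7.2.** *Let $F\in k(t)$ have degree at least $2$, and let $p\in\mathbb P^1(k)$. If $p^\sigma$ is preperiodic for $F^\sigma$ for general $\sigma$, then $p$ is preperiodic for $F$.*

*Proof.* Suppose that $p$ is not preperiodic. Let $A\subset k$ be any finitely generated ring over which $F$ and $p$ are defined, and in which the resultant of $F$ is a unit. It suffices to find $\sigma:A\to\overline{\mathbb Q}$ for which $p^\sigma$ is not preperiodic.

By Cassels' theorem [Ca], there is an embedding $\iota:A\to\mathbb Z_\ell$ for some prime $\ell$. It is a limit of homomorphisms $\sigma:A\to\mathbb Z_\ell$ with algebraic values. To see this, write $\operatorname{Frac}A=\mathbb Q(t_1,\dots,t_e,\theta)$, where the $t_i$ form a transcendence basis. Move the $t_i$ to nearby rational numbers, and follow the simple root $\theta$ by Hensel's lemma.

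For every homomorphism $\sigma:A\to\mathbb Z_\ell$, the map $F^\sigma$ has good reduction. So the periods of its periodic points in $\mathbb P^1(\mathbb Q_\ell)$ are bounded in terms of $\ell$ [Si, Theorems 2.21 and 2.28]. Replacing $F$ by an iterate, we may assume that all these periodic points are fixed.

Let $\Phi$ be the binary form defining the fixed points of $F$. Over $\operatorname{Frac}A$, write $\Phi\circ F=\Psi\Theta$, where $\Psi$ is coprime to $\Phi$ and $\Theta$ divides a power of $\Phi$. The zeros of $\Psi$ are the non-fixed points with fixed image.

View the orbit of $p$ in $\mathbb P^1(\mathbb Q_\ell)$ through $\iota$. It contains no zero of $\Psi$. It cannot accumulate at a zero $q$ of $\Psi$ either. If it did, then since $F$ is $1$-Lipschitz it would converge to the fixed point $F(q)\ne q$. So $|\Psi|_\ell$, evaluated on primitive vectors, has a positive lower bound on this orbit.

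Now take $\sigma$ with algebraic values and close to $\iota$. The orbits of $p^\sigma$ and $p^\iota$ are termwise congruent modulo a high power of $\ell$. Hence $p^\sigma$ is not fixed, and its orbit contains no zero of $\Psi^\sigma$. If $p^\sigma$ were preperiodic, the last non-fixed point of its orbit would be such a zero. So $p^\sigma$ is not preperiodic. ∎

*End of the proof of Theorem 2.* By Lemma 7.1, for general $\sigma$ the curve $C^\sigma$ contains infinitely many preperiodic points. By (3), $p^\sigma$ is then preperiodic. By Lemma 7.2, $p$ is preperiodic.

Replace $f$ by an iterate and $C$ by an image, so that $p$ is fixed. Its local degree $c$ is less than $d=\deg f_E$, because $p$ is not exceptional. Let $N=N(a,b,d,\deg C)$ be as in Proposition 6.1.

For general $\sigma$, the point $p^\sigma$ is fixed with the same local degree, and $C^\sigma$ contains infinitely many preperiodic points. By §5, $C^\sigma$ is preperiodic. By Proposition 6.1, its orbit contains at most $N$ curves.

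Suppose that $C,f(C),\dots,f^N(C)$ are distinct, with irreducible equations $R_0,\dots,R_N$. Then $R_0$ divides each $R_j\circ f^j$. There is also a point $\xi\in C(k)$ with $R_j(f^i(\xi))\ne0$ for all distinct $i,j\le N$. These relations persist under general $\sigma$. They show that the $N+1$ curves $(f^\sigma)^j(C^\sigma)$, for $0\le j\le N$, are distinct. This is a contradiction.

Hence $C$ is preperiodic. This proves Theorem 2, and with it Theorem 1. ∎
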